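\documentclass[prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lr}{\leftrightarrow}
\begin{document}
\title{Order and stiffness of diluted Josephson arrays at the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground state of a Josephson-junction array with small charging energy is studied on an arbitrary graph of bounded degree, with every phase treated quantum mechanically. We prove that the logarithm of the phase correlation equals its spin-wave value up to a factor $1\pm\epsilon$, and that the stiffness equals that of the classical network up to the same factor. How small the charging energy must be depends only on $\epsilon$ and the maximum degree, not on the size or shape of the graph. On the bond-diluted square lattice, long-range order then survives on the percolation cluster up to and including the threshold. The averaged correlation is the connection probability up to a factor close to one, and the ordered phase is ``stiff.''
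\end{abstract}
\maketitle

Two effects work against phase coherence in a randomly diluted superconducting array. Dilution thins out the paths that carry supercurrent, and charging makes the phases fluctuate even at $T=0$. The same competition arises in diluted antiferromagnets, where neutron scattering~\cite{vajk} and quantum Monte Carlo~\cite{sandvik} indicate order up to, or very near, the percolation threshold $p_c$. Either effect alone is well understood. Their combination is hardest at $p_c$, where the cluster consists of ``blobs'' joined by one-dimensional ``links'' of unbounded length, and a quantum chain has no long-range order (LRO).

Bray-Ali and Moore~\cite{bm} showed that LRO can pass through such links when the blobs are treated classically. Within that approximation they found a stiff phase with the classical conductivity exponent and, at larger charging energy, a floppy one. With Senthil and Vishwanath they later supported LRO by a spin-wave calculation and a real-space renormalization group for slow blobs~\cite{bmsv}. The scaling theory of Vojta and Schmalian~\cite{vs} assumes this order, and simulations agree with it~\cite{mc}. Proofs have been confined to more regular geometries: the undiluted rotor lattice~\cite{wps}, the Kosterlitz-Thouless phase of the planar XY model~\cite{fs}, and classical models on supercritical clusters, at temperatures that depend on the dilution~\cite{dg}. We know of no proof of continuous symmetry breaking on a critical planar cluster.

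This paper gives one for the Josephson-junction model of Ref.~\cite{bm},
\begin{equation}
H=E_C\sum_i(n_i-n_0)^2+E_J\sum_{\langle ij\rangle}[1-\cos(\theta_i-\theta_j)],
\label{H}
\end{equation}
with integer $n_0$, which may be set to zero. Let the sites and junctions form a finite connected graph $G$ with degrees at most $D$, where $D\ge2$, and Laplacian $L$. For sites $x\ne y$ put $\delta=\delta_x-\delta_y$ and
\begin{equation}
g=\sqrt{2E_C/E_J},\qquad \Gamma=\tfrac14\,\delta\cdot L^{-1/2}\delta .
\end{equation}
The spin-wave approximation to the ground-state correlation is $e^{-g\Gamma}$~\cite{bmsv}. For the stiffness, fix the phase to $0$ on a set $\mathcal X$ and to $\Theta$ on a disjoint set $\mathcal Y$. Let $E(\Theta)$ be the ground-state energy and $\rho_s=E''(0)$. Let $\mathcal C$ be the conductance between $\mathcal X$ and $\mathcal Y$ when every edge is a unit resistor.

Our main conclusion is that both classical estimates are correct on every graph. {\it For each $D$ and $\epsilon>0$ there is $g_0>0$ such that, for $g<g_0$ and all $G,x,y,\mathcal X,\mathcal Y$,}
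\begin{gather}
e^{-(1+\epsilon)g\Gamma}\le\langle\cos(\theta_x-\theta_y)\rangle\le e^{-(1-\epsilon)g\Gamma},\label{R1}\\
(1-\epsilon)E_J\,\mathcal C\le\rho_s\le E_J\,\mathcal C.\label{R2}
\end{gather}
Now remove each bond of the square lattice with probability $p$, so that $p_c=1/2$. Define correlations as limits over free boxes, and let $\tau(x,y)$ be the probability that $x$ and $y$ are connected. {\it There are absolute constants $g_1>0$ and $C$ such that, for $g<g_1$, all $p\le p_c$ and all $x,y$, the disorder average obeys}
\begin{equation}
e^{-Cg}\,\tau(x,y)\le\overline{\langle\cos(\theta_x-\theta_y)\rangle}\le\tau(x,y).
\label{R3}
\end{equation}

We first collect the spin-wave estimates and prove the upper bounds. We next reduce the lower bounds to the problem of inferring a phase difference from noisy data, following Garban and Spencer~\cite{gs}, who built on Refs.~\cite{nishimori,abbe}. Their estimator averages over paths that rarely intersect, and such paths do not exist over a long link. We replace it by a multiscale removal of vortices that works on every graph. Finally, we bound $\Gamma$ on percolation clusters. Unless marked otherwise, constants $C,c>0$ depend only on $D$ and $\epsilon$, and $g$ is small in terms of these. Constants $C_D$ depend only on $D$.

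First consider the harmonic theory. Let $\mu(\lambda)$ be the squared norm of the projection of $\delta$ on the eigenvectors of $L$ with eigenvalue at most $\lambda$. Let $d_{xy}$ be the graph distance, and let $V_r$ be the smaller of the numbers of sites within distance $r$ of $x$ and of $y$. Then
\begin{equation}
\Gamma=\frac14\int_0^\infty\mu(t^{-2})\,dt,\qquad
\mu(\lambda)\le\min\Big\{2,\ d_{xy}\lambda,\ 8r\lambda+\frac8{V_r},\ 16\sqrt\lambda\Big\}.
\label{mu}
\end{equation}
The bound is a standard one (compare Ref.~\cite{log}). Indeed, $\mu(\lambda)$ is the maximum of $(w_x-w_y)^2$ over unit vectors in that eigenspace. Such a vector changes by at most $\sqrt{r\lambda}$ along a path of length $r$, and each ball contains a site with $|w|\le V_r^{-1/2}$. This gives the second and third entries. For the last, take $r=\lfloor\lambda^{-1/2}\rfloor$ and note that either $r>d_{xy}$ or $V_r\ge r+1$. Also $\Gamma\ge c$, since $L\le2D$.

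Measure imaginary time $s$ in units of $(2E_CE_J)^{-1/2}$. The action is
\begin{equation}
S=\frac1g\int ds\Big\{\frac12\sum_i\dot\theta_i^2+\sum_{\langle ij\rangle}[1-\cos(\theta_i-\theta_j)]\Big\},
\label{S}
\end{equation}
and the ground state is the limit of long time slabs with free ends. The potential $h(s)=\frac12L^{-1/2}e^{-|s|\sqrt L}\delta$ satisfies
\begin{equation}
\delta\cdot h(0)=2\Gamma,\qquad\int\|\dot h\|^2ds=\int\|\nabla h\|^2ds=\Gamma,\qquad
\|\dot h(s)\|^2=\|\nabla h(s)\|^2\le\frac C{1+|s|},
\label{h}
\end{equation}
where the last estimate uses (\ref{mu}).

The upper bound in (\ref{R1}) follows from the McBryan-Spencer shift~\cite{ms} $\theta\to\theta+igh$. The observable gains a factor $e^{-2g\Gamma}$. Since $|\nabla h|\le1$ on each edge, the modulus of the weight grows by at most $e^{(1+g)g\Gamma}$. For the upper bound in (\ref{R2}), translate the untwisted ground state by $\Theta$ times the electrical potential and use it as a trial state. The sine terms vanish by the symmetry $\theta\to-\theta$, leaving $E(\Theta)-E(0)\le E_J\mathcal C\Theta^2/2$.

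The lower bounds use two inequalities for the classical XY model with nonnegative couplings on a finite graph. For integer $\nu$, the correlation $\langle\cos\nu(\theta_x-\theta_y)\rangle$ is nondecreasing in each coupling, and so cannot decrease when vertices are identified~\cite{ginibre}. It is also at least $\langle\cos[\nu(\theta_y-\theta_x)+\alpha]\rangle$, for any $\alpha$, computed with arbitrary phase shifts in the bond cosines~\cite{mmp}. Both apply to (\ref{S}), which is the limit $\Delta s\to0$ of XY models with couplings $1/(g\Delta s)$ in time and $\Delta s/g$ in space.

Fix a small $\eta>0$, depending on $D$ and $\epsilon$, and put $\kappa=1-4D\eta$. Cut time into intervals of length $\eta$, labelled by $t\in\Z$. Fix also a closed walk, the {\it tour}, that crosses each edge of $G$ exactly twice. It visits each site at most $D$ times. In each interval, replace the time line of each site by copies that share its time coupling, as follows.
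\begin{itemize}
\item One copy with share $\kappa$, attached at both ends, forms a {\it main} time bond.
\item For each visit of the tour, a copy with share $\eta$, attached at both ends, forms an {\it auxiliary} time bond.
\item Each edge receives three pairs of copies with share $\eta$, attached only at the initial time. One pair is joined by the fraction $j=\kappa$ of the Josephson coupling and forms a main space bond. The other two have $j=\eta$ and form auxiliary space bonds, one for each crossing of the tour.
\end{itemize}
Identifying the copies and restoring unused couplings recovers (\ref{S}), so correlations have not increased. Integrating out the copies leaves a model on $G\times\Z$ with a weight $W_b(\nabla_b\theta)$ on each bond $b$. Time bonds have periodized Gaussian weights. For space bonds,
\begin{equation}
W(\theta)=\E\exp\Big\{-\frac jg\int_0^\eta[1-\cos(\theta+B_s)]\,ds\Big\},
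\end{equation}
where $B_s$ is a Brownian motion of variance $2gs/\eta$.

Assign to the bonds independent {\it noise} variables in $[-\pi,\pi]$ with densities proportional to $W_b$. Write $A'$ for the main noise and $A$ for the auxiliary noise. Splitting on the event $\sup|B_s|\le|\theta|/2$ gives $W(\theta)\le Ce^{-c\theta^2/g}$. As $g\to0$, $W(\sqrt g\,u)$ tends to a multiple of $e^{-au^2/2}$, with $a=j\eta\tanh(\sqrt{2j\eta})/\sqrt{2j\eta}$, by the harmonic-oscillator kernel. By dominated convergence, the variance of the noise on a space bond is asymptotic to $g/a$. Thus all noise variables are symmetric, and
\begin{equation}
\E e^{\lambda A_b},\ \E e^{\lambda A'_b}\le e^{Cg\lambda^2},\qquad
\E(A'\cdot F)^2\le(1+C_D\eta)\,g\,\mathcal E(F),\qquad
\mathcal E(F)=\sum_{\rm space}\frac{F_b^2}\eta+\sum_{\rm time}\eta F_b^2 .
\label{noise}
\end{equation}

Let $\Phi$ be a function of finitely many noise variables modulo $2\pi$. Suppose that it changes by $\nu(\chi_y-\chi_x)$ modulo $2\pi$ when a gradient $\nabla\chi$ is added to the noise, where $x$ and $y$ are taken at time $0$. Then
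\begin{equation}
\langle\cos\nu(\theta_x-\theta_y)\rangle\ge\E\cos\Phi .
\label{est}
\end{equation}
To see this, use the noise as phase shifts and take $\alpha=\Phi$ in the second inequality above. The lower bound is the thermal average of $\cos\Phi$ evaluated at the noise plus $\nabla\theta$. After averaging over the noise, this sum has the same law as the noise itself, because the partition function is gauge invariant. This is Nishimori's identity~\cite{nishimori,gs}.

We construct $\Phi$ from the auxiliary bonds. Unroll the tour into a ring with one site for each visit, and join successive visits to the same site of $G$ by {\it chords}. In the resulting graph $\hat G$ each site has at most two chords. The noise $A$ lives on the ring and time bonds of $\hat G\times\Z$, and we set $A=0$ on chord bonds. A plaquette is an edge of $\hat G$ times an interval $[t,t+1]$. Let $dA$ be the circulation around plaquettes and $\partial$ the transpose of $d$. Then $dA$ is gauge invariant.

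The ring plaquettes form a cylinder, and the plaquettes of each chord form a line. We call each of these a {\it layer} and give it the maximum-norm distance. A variable attached to a bond or plaquette is {\it $\ell$-local} if it depends only on $A$ within distance $\ell$, on the cylinder, of the corners or ends of that object. Such variables are independent when they lie in one layer at mutual distances above $3\ell$. Each $\ell$-local bond variable shares noise with at most $C\ell^2$ others.

The central step is that the real flux $dA$ can be recovered from its value modulo $2\pi$, up to rare vortex dipoles. {\it Let $\ell_0=1/g$ and $\ell_{k+1}=\ell_k^{25}$. There are integer bond fields $m^k$, $k\ge1$, and integer plaquette fields $q^k$, $k\ge0$, which are odd in $A$, $\ell_k$-local and bounded by $\ell_k$, with the following properties. At each plaquette,
\begin{equation}
\phi^k=d\Big(A+2\pi\sum_{j=1}^km^j\Big)+2\pi q^k
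\label{unwrap}
\end{equation}
is a function of $dA$ modulo $2\pi$ within time distance $\ell_k$. Moreover, with $s_k=\sup_\alpha\Prob(q^k_\alpha\ne0)$,
\begin{equation}
\Prob(m^k_b\ne0)\le\ell_k^{-10},\qquad s_k\le\ell_k^{-300}\ \ (k\text{ odd}),\qquad s_k\le\ell_k^{-10^4}\ \ (k\text{ even}).
\label{rare}
\end{equation}
This remains true if some of the $A_b$ are set to zero.}

The proof is by induction. Its use of neutral clusters and logarithmic test functions comes from Fr\"ohlich and Spencer~\cite{fs}, and its hierarchy of sparse errors from work on error correction~\cite{gacs}. A related reconstruction problem was studied in Ref.~\cite{gsep}. Let $\phi^0=[dA]$, where $[\cdot]$ is the principal value. Then $s_0\le2e^{-c/g}$ by (\ref{noise}).

Given level $k$, write $\ell=\ell_k$. If $k$ is even we treat the ring layer, and if $k$ is odd we treat each chord layer separately. Set
\[
K=10^8,\qquad N=8K^2+1,\qquad R=\ell^6,\qquad r_i=\ell^{5+i/N}\quad(0\le i\le N).
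\]
We may assume $r_{i+1}\ge2r_i$. For each plaquette $\alpha$ of the layer and each $i<N$, the {\it test} $\psi$ equals $1$ within distance $r_i$ of $\alpha$, vanishes beyond $r_{i+1}$, and is linear in the logarithm of the distance in between.

In the ring layer put $\Psi=\psi$. A chord, together with the arc of the ring between its ends, forms a cycle. In a chord layer let $\Psi$ be the same radial function on the cylinder over this cycle, oriented consistently with the chord. In both cases $\partial\Psi$ consists of differences of neighboring values on a cylinder. Whatever the circumference,
\[
|\partial\Psi|\le\ell^{-5},\qquad\|\partial\Psi\|^2\le CN/\ln\ell .
\]
The {\it reading} of the test is
\begin{equation}
z(\psi)=\frac{\phi^k\cdot\Psi}{2\pi}=q^k\cdot\Psi+\Big(\frac A{2\pi}+\sum_{j=1}^km^j\Big)\cdot\partial\Psi .
\label{read}
\end{equation}

Say that the test {\it fails} if the last term has modulus at least $1/2$. This has probability at most $\ell^{-K}$. To prove it, color the bonds with $C\ell_j^2$ colors so that the $m^j_b$ of one color are independent. Apply H\"older's inequality to the exponential of $\lambda=4K\ln\ell$ times that term, with exponent $2$ for $A$ and $\ell_j^3$ for each color of $m^j$. The reciprocal exponents sum to less than one. Each variable $\xi=\ell_j^3\lambda m^j_b(\partial\Psi)_b$ is symmetric with $|\xi|\le1$, so $\E e^\xi\le e^{\E\xi^2}$. The logarithm of the exponential moment is therefore at most
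\[
\Big(Cg+\sum_{j\ge1}\ell_j^{3+2-10}\Big)\lambda^2\|\partial\Psi\|^2\le CgK^2N\ln\ell .
\]
Markov's inequality gives the claim for small $g$.

Tests also detect net charge. By an $r$-component of a set we mean a component formed by joining points at distance at most $r$. {\it Let an integer field $w$ in a layer be supported in a set covered by $2K$ balls of radius $3\ell$. If $|w\cdot\psi|<1$ for all tests centered in an $R$-component of that set, the total of $w$ on the component is zero.} Indeed, the distances within the set lie in $(2K)^2$ intervals of length $12\ell$. Each interval meets at most two of the $N$ ranges $(r_i,r_{i+1}]$, so some range contains no distance. For that $i$, being within distance $r_i$ is an equivalence relation on the set, and $w\cdot\psi$ is the total charge of the class of the center. This integer must vanish, and the component is a union of classes. We call this the neutrality rule.

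A plaquette is an {\it alarm} if some test centered there has $|z(\psi)|\ge1/2$. A {\it group} is an $\ell^7$-component of the alarms. An {\it explanation} at $\alpha$ is an integer field $q$ on the ball of radius $\ell^9$ about $\alpha$ with three properties:
\begin{itemize}
\item $|q|\le\ell$;
\item its support is covered by $K$ balls of radius $3\ell$;
\item $|z(\psi)-q\cdot\psi|<1/2$ for all tests centered within $\ell^9/2$ of $\alpha$.
\end{itemize}
If an explanation exists, all alarms in this last region lie within $R$ of its support. A group containing $\alpha$ then has diameter at most $2K\ell^7$.

Order the plaquettes by time and then by position. Suppose that $\alpha$ is the first element of a group and has an explanation $q$. Define $\hat q_\alpha$ as the total of $q$ over the $R$-components of its support that meet the group. In all other cases set $\hat q_\alpha=0$.

This value does not depend on the explanation. For two explanations $q$ and $q'$, consider an $R$-component of the union of their supports that meets the group. Its diameter is below $\ell^7$, so it meets no other group. The neutrality rule applied to $q-q'$ shows that $q$ and $q'$ have the same total on it. The $R$-components of the support of $q$ inside it either meet the group or contain no alarm. Those with no alarm are neutral, by the rule applied to $q$, and the same holds for $q'$. Summing gives the claim. Hence $\hat q$ is an odd function of the readings within distance $\ell^9$, and $|\hat q|\le\ell^4$.

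Put $\phi^{k+1}=\phi^k-2\pi\hat q$ and $w=q^k-\hat q$. Take each $\ell^8$-component of the support of $w$ in the layer that is neutral and has diameter at most $\ell^9$. Move its charges to its first plaquette along fixed shortest paths in the layer. The signed charges crossing the bonds define $m^{k+1}$. Within the layer, $dm^{k+1}$ equals $w$ on these components and zero elsewhere. Set $q^{k+1}=w-dm^{k+1}$ on all plaquettes, so that (\ref{unwrap}) holds at level $k+1$. The new fields are odd, $\ell^{10}$-local and bounded by $\ell^{24}$. A ring step can add charges to chord layers, but a chord step changes only its own layer.

It remains to check (\ref{rare}). A nonzero new field requires a nonzero $q^k$ or a failed test nearby. Counting the possible locations gives
\[
\Prob(m^{k+1}_b\ne0),\ s_{k+1}\le\ell^{30}(s_k+\ell^{-K}).
\]
This proves the first bound in (\ref{rare}), and the second when $k+1$ is odd.

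For the third, call $\alpha$ {\it good} if the following hold in the ball of radius $\ell^{10}$ about it in the treated layer. The support of $q^k$ is covered by $K$ balls of radius $3\ell$, and no test fails. In a chord step we also require $q^k=0$ on the ring plaquettes used by these tests.

Near a good $\alpha$, the restriction of $q^k$ is an explanation at every plaquette, by (\ref{read}). So $w$ splits into neutral pieces of diameter at most $\ell^8$. Each piece is either a group together with the $R$-components that meet it, or an $R$-component without alarms. The support of $w$ is covered there by $K$ balls of radius $2R$. Its $\ell^8$-components near $\alpha$ are therefore neutral and have diameter at most $\ell^9$, and $q^{k+1}_\alpha=0$.

If the covering condition is violated, $q^k$ is nonzero at $K+1$ plaquettes at mutual distances above $3\ell$, and these events are independent. In a ring step, therefore,
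\[
\Prob(q^{k+1}_\alpha\ne0)\le(\ell^{21}s_k)^{K+1}+N\ell^{21-K}\le\ell^{-K/2}=\ell_{k+1}^{-2\cdot10^6}
\]
on ring plaquettes. In the following chord step the same estimate gains one term, from the condition on the ring. It gives $\ell_{k+1}^{-K/2}+\ell_{k+1}^{21-2\cdot10^6}\le\ell_{k+2}^{-10^4}$. This completes the induction.

We now assemble the estimator. Choose one ring edge for each edge of $G$, and the first visit for each site. This pairs each main bond $b$ with a parallel auxiliary bond $\bar b$. A flow $F$ on $G\times\Z$ lifts to a flow $f$ on $\hat G\times\Z$. Put $f_{\bar b}=F_b$ and $f=0$ on the other ring and time bonds, and choose the chord currents so that all sources sit at first visits. The chords of a site form a path, so this choice is unique. The lift preserves integrality. The chord currents at a site and time are linear in the spatial currents there and bounded by the sum of their moduli.

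Let $\gamma$ be an integer flow of strength $\nu$ from $x$ to $y$ at time $0$, with lift $\bar\gamma$. Call $F$ {\it admissible} if it has finite support, the same sources as $\gamma$, and $\sum_tF(e,t)=\gamma(e)$ for each edge $e$. Then $\bar\gamma-f=\partial U$, where $U(e,t)$ is, up to orientation, the sum of $\bar\gamma-f$ on $e$ up to time $t$. The field $U$ has finite support. Take
\[
\Phi=A\cdot\bar\gamma-\phi^k\cdot U+\sum_bF_b\,[A'_b-A_{\bar b}] .
\]
The first term transforms as (\ref{est}) requires, and the others are gauge invariant.

Define $2\pi m^0_{\bar b}=[A'_b-A_{\bar b}]-(A'_b-A_{\bar b})$, with $m^0=0$ on other bonds. This field is odd, has independent entries in $\{0,\pm1\}$, and obeys the first bound in (\ref{rare}). If $q^k$ vanishes on the support of $U$, then (\ref{unwrap}) gives $\Phi\equiv Z_k$ modulo $2\pi$, where
\begin{equation}
Z_k=A'\cdot F+2\pi\sum_{j=0}^km^j\cdot f .
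\end{equation}
Hence
\begin{equation}
\langle\cos\nu(\theta_x-\theta_y)\rangle\ge\E\cos Z_k-2\,\Prob(q^k\not\equiv0\text{ on the support of }U).
\label{master}
\end{equation}
The $m^j_b$ have mean zero, so locality and (\ref{rare}) give, for any bond field $f$,
\begin{equation}
\E(m^j\cdot f)^2\le C\ell_j^2\,\ell_j^2\,\ell_j^{-10}\|f\|^2=C\ell_j^{-6}\|f\|^2 .
\label{var}
\end{equation}

To prove (\ref{R1}), take $\nu=1$. On the time bonds from $t$ to $t+1$ let $F$ be $-\dot h((t+\frac12)\eta)$. On the space bonds at time $t$ let $F$ be the integral of $-\nabla h$ over $|s-t\eta|\le\eta/2$. This is a unit flow from $x$ to $y$. The Cauchy-Schwarz inequality, the convexity of $\|\dot h\|^2$ on each half-line and (\ref{h}) give
\begin{equation}
\mathcal E(F)\le2\Gamma,\qquad\|F(\cdot,t)\|^2,\ \|f(\cdot,t)\|^2\le\frac C{1+|t|}.
\label{slice}
\end{equation}

At fixed $G$ this flow decays exponentially in $t$, and it is a limit in norm of admissible flows. Truncate it at times $\pm T$, close it with spatial currents in the last slices, and spread the circulation $\gamma-\sum_tF$ evenly over $T$ slices. All three changes tend to zero in norm. Letting $k\to\infty$ in (\ref{master}) and then $T\to\infty$, we obtain from (\ref{var})
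\[
\langle\cos(\theta_x-\theta_y)\rangle\ge\E\cos Z_\infty .
\]

A variance bound is not enough here, since $g\Gamma$ may be large. Divide time into shells $I_i=\{t:2^i\le|t|+1<2^{i+1}\}$, $i\ge0$. A term $A'_bF_b$ of $Z_\infty$ at time $t$ uses only noise at that time. A term $m^j_bf_b$ uses only noise in $[t-2\ell_j,t+2\ell_j]$. Let $\Delta_i$ be the sum of the terms whose time range lies in $I_i$. Let $\Delta'_i$ be the sum of those whose range meets $I_i$ and a lower shell, but no higher one.

The terms of $\Delta_i'$ lie within $2\ell_j$ of $\pm(2^i-1)$, where (\ref{slice}) bounds the squared norm of $f$ by $C\ell_j^22^{-i}$. By (\ref{var}),
\[
\E|\Delta'_i|\le C\sum_{j\ge0}\ell_j^{-2}\,2^{-i/2}\le Cg^22^{-i/2}.
\]
Let $\mathcal E_i\le C$ be the part of $\mathcal E(F)$ in $I_i$. By (\ref{noise}) and (\ref{var}),
\[
a_i=\E\cos\Delta_i\ge1-\tfrac12\E\Delta_i^2\ge e^{-(1+C_D\eta)g\mathcal E_i/2}.
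\]
Put $c_i=\E\cos\sum_{i'\le i}(\Delta_{i'}+\Delta'_{i'})$ and $c_{-1}=1$. Since $\Delta_i$ is symmetric and independent of the earlier terms, $|c_i-a_ic_{i-1}|\le\E|\Delta'_i|$. Dividing by $a_0\cdots a_i\ge e^{-Cg(i+1)}$ and summing over $i$ gives
\[
\E\cos Z_\infty\ge(1-Cg^2)\prod_ia_i\ge(1-Cg^2)\,e^{-(1+C_D\eta)g\Gamma}.
\]
Because $\Gamma\ge c$, choosing first $\eta$ and then $g$ small proves (\ref{R1}).

The same estimator gives the stiffness. Take the slab $|t|\le T$, and identify all space-time points over $\mathcal X$, and likewise over $\mathcal Y$. In the units of (\ref{S}), the phase difference $\Theta$ of the two contacts has density proportional to $\langle1|e^{-2T\eta H(\Theta)}|1\rangle$. The Hamiltonian $H(\Theta)$ has a simple positive ground state, and $E(\Theta)$ is analytic.

The only minimum of $E$ is at $\Theta=0$. This follows from the Perron-Frobenius argument in the charge basis, where carrying one pair from $\mathcal X$ to $\mathcal Y$ is a closed loop with phase $\Theta$. Laplace's method then gives, for each fixed integer $\nu\ge1$,
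\begin{equation}
\lim_{T\to\infty}2T\eta\,\langle1-\cos\nu\Theta\rangle=\frac{\nu^2}{2E''(0)},
\label{laplace}
\end{equation}
with the value $\infty$ if $E''(0)=0$.

Enlarge $G$ by attaching a path of $T$ edges to each contact site. Join the free ends belonging to $\mathcal X$ by a further path, and do the same for $\mathcal Y$. Let $x$ and $y$ be one free end of each kind. Use a tour of the enlarged graph, with $D+1$ in place of $D$, and put zero noise on all bonds over added sites and edges. Gauge transformations of the model with identified contacts extend by constants to the added parts. So (\ref{master}) holds for $\langle\cos\nu\Theta\rangle$, provided $\Phi$ uses only noise in the slab.

Let $i$ be the unit electrical current from $\mathcal X$ to $\mathcal Y$, so that $\|i\|^2=1/\mathcal C$. Extend it along the added paths to a flow from $x$ to $y$. It is rational, so $\gamma=\nu i$ is an integer flow for some $\nu$ independent of $T$. Let $F$ equal $\gamma/M$ on each of the $M\sim2T$ slices with $|t|\le T-T^{2/3}$, fed by time currents at $x$ and $y$. This flow is admissible. Choose the even $k$ with $\ell_k\le\sqrt T<\ell_{k+2}$. Then $\Phi$ uses only the slab. At fixed $G$, the last term of (\ref{master}) is $O(T^2\ell_{k+2}^{-16})=O(T^{-6})$.

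An odd local function vanishes when all its noise does. Hence $m^j$ vanishes at graph distance above $\ell_j+2$ from $G$, and in particular on the time currents. The squared currents entering at the contact sites sum to at most $2D/\mathcal C$. So the part of $f$ within that distance has squared norm at most $C\ell_j\nu^2/(M\mathcal C)$. Equations (\ref{noise}) and (\ref{var}) now give
\[
\langle1-\cos\nu\Theta\rangle\le\tfrac12\E Z_k^2+O(T^{-6})\le(1+C_D\eta)\frac{g\nu^2}{2\eta M\mathcal C}+O(T^{-6}).
\]
By (\ref{laplace}), $E''(0)\ge\mathcal C/[(1+C_D\eta)g]$. Multiplying by the energy unit $gE_J$ proves (\ref{R2}).

The remainder of the paper concerns the diluted square lattice. Constants are now absolute, and in particular uniform in $p\le p_c$. Let $B_n=[-n,n]^2$ and $|y|=\|y\|_\infty$. Let $\pi(n)$ be the probability that $0$ is connected to the boundary of $B_n$, and $\pi(n,n')$ the probability that $B_n$ is connected to the boundary of $B_{n'}$. Besides the FKG and BK inequalities, we use four standard consequences of box-crossing estimates~\cite{bk,kesten87}.
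\begin{enumerate}
\item For $n'\ge2n$, the annulus $B_{n'}\setminus B_n$ contains an open circuit around $B_n$ with probability at least $\max\{c,1-C(n/n')^c\}$.
\item For $n\le n'$, $\pi(n)\pi(n,n')\le C\pi(n')$ and $\pi(n)\le C(n'/n)^{1/2}\pi(n')$.
\item $c\,\pi(|y|)^2\le\tau(0,y)\le C\pi(|y|)^2$.
\item There are $c_0\in(0,\frac12]$ and a length $\xi(p)\le\infty$ with $\pi(n)\le C\min(n,\xi)^{-c_0}$. A $3s\times s$ rectangle lacks a lengthwise open crossing with probability at most $Ce^{-cs/\xi}$.
\end{enumerate}
The second and third imply $\sum_{v\in B_{2n}}\tau(0,v)\le Cn^2\pi(n)^2$.

Take $x=0$ and condition on $0\lr y$. Distances and the volumes $V_r$ now refer to the open cluster. Let $G$ be the finite subgraph induced by the two balls of radius $d_{xy}$ about $x$ and $y$. The bound (\ref{mu}) holds on $G$ with these distances and volumes, since for $r>d_{xy}$ its second entry is smaller than its third.

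We show that for each large $t$ there are $r\le Ct^{1-c}$ and $V\ge ct^{1+c}$ such that
\begin{equation}
\Prob(d_{xy}\le r\ \text{or}\ V_r\ge V\mid0\lr y)\ge1-Ct^{-c}.
\label{geo}
\end{equation}
The mechanism is Kesten's~\cite{kesten86}: paths use only the backbone, which is a small part of the mass of the cluster. Let $n$ be the least integer with $n^2\pi(n)^{3/2}\ge t$. Then $n^2\pi(n)^{3/2}\le4t$ and $t^{1/2}\le n\le Ct^{4/5}$. Put $\sigma=c_0/60$.

Suppose first that $\pi(n)\le n^{-6\sigma}$. Take
\[
r=n^{2+2\sigma}\pi(n)^2\le4tn^{-\sigma},\qquad 2V=n^{2-\sigma}\pi(n)\ge tn^{2\sigma}.
\]
If $|y|\le4n$, put $n'=n^{1+\sigma/2}$. By FKG, with conditional probability at least $1-Cn^{-c}$ there is a circuit in $B_{n'}\setminus B_{4n}$. In that case $0$ and $y$ are connected inside $B_{n'}$. By BK,
\[
\E[d_{xy};\,0\lr y\text{ in }B_{n'}]\le\sum_{v\in B_{n'}}\tau(0,v)\tau(v,y)\le C\tau(0,y)\,n^{2+\sigma}\pi(n)^2,
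\]
because one of $|v|$ and $|v-y|$ is at least $|y|/2$. Markov's inequality gives (\ref{geo}).

If $|y|>4n$, let $\mathcal K$ be the cluster of $0$ inside $B_n$. Let $\Sigma$ be the sum of the distances, within $\mathcal K$, from $0$ to its sites. By BK,
\[
\E\Sigma\le\sum_{v,v'\in B_n}\tau(0,v)\tau(v,v')\le Cn^4\pi(n)^4 .
\]
The event $0\lr y$ requires a connection from $B_n$ to the boundary of $B_{|y|/2}$, and one from $y$ to distance $|y|/3$. These are independent of $\Sigma$ and of each other, and their joint probability is at most $C\tau(0,y)/\pi(n)$. Hence $\E[\Sigma\mid0\lr y]\le Cn^4\pi(n)^3$, and $\Sigma\le rV$ except with conditional probability $Cn^{-\sigma}$.

To bound $|\mathcal K|$ from below, count the sites of $B_{4s}\setminus B_{2s}$ that are connected, within $B_{8s}\setminus B_s$, to an open circuit around the origin in that annulus. A site is counted if it is connected to distance $16s$ and both $B_{2s}\setminus B_s$ and $B_{8s}\setminus B_{4s}$ contain circuits. By FKG the mean count is at least $cs^2\pi(s)$. Every counted site is connected to distance $s$, so two sites at distance $u$ are both counted with probability at most $C\pi(u)\pi(s)$. The second moment is therefore at most $Cs^4\pi(s)^2$, and the count exceeds $cs^2\pi(s)$ with probability at least $c$.

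These events are increasing, and they are independent as $s$ runs over the powers of $8$ in $[n^{1-\sigma/3},n/8]$. One of them occurs with conditional probability at least $1-Cn^{-c}$. The path from $0$ to $y$ meets each of the circuits before leaving $B_n$, so then $|\mathcal K|\ge2V$. Together with $\Sigma\le rV$, this leaves at least $V$ sites within distance $r$ of $0$. The same argument at $y$ gives (\ref{geo}).

Suppose instead that $\pi(n)>n^{-6\sigma}$. Then $\xi\le Ct^{1/10}$. Put $s=\lceil t^{1/8}\rceil$. Consider all $3s\times s$ and $s\times3s$ rectangles with corners in $s\Z^2$ within distance $t^{3/4}$ of $0$. Except with conditional probability $Ct^2e^{-ct^{1/40}}$, all are crossed lengthwise, and likewise around $y$.

The crossings around each point form a connected net with at least $ct^{5/4}$ sites. Any two of its sites are joined through $Ct^{3/4}/s$ crossings, each of length at most $Cs^2$, so the net has diameter at most $Ct^{7/8}$. It also contains a circuit around the point within distance $Cs$. A self-avoiding path from $0$ to $y$ therefore either has length at most $Cs^2$, or meets each net within $Cs^2$ steps of the corresponding end. This gives (\ref{geo}) with $r=Ct^{7/8}$ and $V=ct^{5/4}$.

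On the event in (\ref{geo}), Eq.~(\ref{mu}) gives $\mu(t^{-2})\le Ct^{-1-c}$. Off it, $\mu(t^{-2})\le16/t$. Integrating over $t$,
\[
\E[\Gamma\mid x\lr y]\le C .
\]
Restoring the rest of the cluster can only increase the correlation~\cite{ginibre}. So (\ref{R1}) with $D=4$, together with Jensen's inequality, gives the lower bound in (\ref{R3}). The upper bound holds because phases in different clusters are uncorrelated.

These results have direct consequences for the phase diagram. At $p_c$, two sites conditioned to lie in the same cluster have mean correlation $1-O(g)$, however far apart they are. For $p<p_c$, $\tau(x,y)$ tends to $P_\infty^2$ at large distance, where $P_\infty$ is the density of the infinite cluster. The order parameter then lies between $e^{-Cg}P_\infty$ and $P_\infty$. The phase boundary is thus pinned at $p_c$ for all $g<g_1$, and the order parameter and correlation function have the percolation exponents, as predicted in Ref.~\cite{vs}. Equation (\ref{R2}) holds for each realization of the disorder, so the stiffness has exactly the scaling of the random resistor network. This establishes the stiff phase of Ref.~\cite{bm} with quantum blobs, and excludes a floppy phase at small $g$.

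In conclusion, weak charging changes the stiffness of a Josephson network, and the logarithm of its spin-wave correlations, only by factors close to one, whatever the geometry. On the square lattice this is enough for order at the percolation threshold. The thresholds on $g$ supplied by the proof are extremely small, and the argument does not decide whether a floppy phase occurs at larger $g$. It also relies on correlation inequalities for $O(2)$ phases, so it does not cover noninteger $n_0$, $O(N)$ rotors with $N\ge3$, or the Heisenberg antiferromagnet.

\end{document}
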